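# Noetherian PBW algebras of finite global dimension are Artin–Schelter regular domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every noetherian PBW algebra of finite global dimension is an Artin–Schelter regular domain, for any number of generators and over any field. More generally, this holds for every noetherian graded algebra whose algebra of leading monomials has finite global dimension. For the domain property, right noetherianity suffices. By examples of Rogalski and Sierra, "PBW" cannot be weakened to "Koszul", and "noetherian" cannot be replaced by "domain".

**MSC:** 16S37, 16E65, 16P40

**Keywords:** PBW algebras, Artin–Schelter regular algebras, noetherian algebras, Gröbner bases, local cohomology

## 1 Introduction

We work over an arbitrary field $\mathbb K$. All algebras are finitely generated and connected graded, and $A_+$ is the augmentation ideal. Modules are graded, $H_M$ is the Hilbert series of $M$, and $M^*$ is its graded dual. The groups Hom and Ext collect homogeneous elements of all degrees. *Noetherian* means noetherian on both sides.

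An algebra $A$ is *Artin–Schelter regular* of dimension $n$ if it has global dimension $n$, has polynomial growth, and satisfies on both sides
$$
\operatorname{Ext}^i_A(\mathbb K,A)=0\ \text{ for } i\neq n,\qquad \dim\operatorname{Ext}^n_A(\mathbb K,A)=1 .
$$

Iyudu and Shkarin [IS] classified the quadratic algebras with Hilbert series $(1-t)^{-3}$. They observed from their tables that the regular ones are exactly the domains. One would like a ring-theoretic condition that forces regularity in any number of variables, where no classification is available. This leads to two long-standing questions about a noetherian algebra $A$ of finite global dimension.

* **(Q1)** Is $A$ a domain? For local rings this question goes back to Walker [W] and Ramras [Ra]; see [RR] for a recent account.
* **(Q2)** Is $A$ Artin–Schelter regular?

The published positive answers restrict either the dimension or the noncommutativity. Snider [Sn] answered the local form of (Q1) in dimension 3, and Stephenson and Zhang [SZ2] treated (Q2) in dimension 3. Artin, Tate and Van den Bergh [ATV] answered (Q1) for regular algebras of dimension at most 4. Both answers are positive for PI algebras [StZ] and for algebras with enough normal elements [Z]. Binomial skew polynomial rings are regular noetherian domains by Gateva-Ivanova and Van den Bergh [GV].

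In general the answer to (Q2) is negative. Rogalski and Sierra [RS] constructed noetherian Koszul domains of global dimension 4, with Hilbert series $(1-t)^{-4}$, which are not regular.

We show that both answers are positive for PBW algebras. There is no restriction on the dimension or on the coefficients of the relations, and no normal elements are assumed.

### 1.1 Ordered bases and regular sequences

Present $A$ by a finite, linearly ordered set of homogeneous generators of positive degree. Compare words first by degree and then lexicographically from the left. A word is *normal* if it is not the leading word of a relation. The normal words form a basis of $A$, and subwords of normal words are normal. The *algebra of leading monomials* is the quotient of the free algebra by the non-normal words.

As in [PP], $A$ is a *PBW algebra* if the generators form a basis of $A_1$ and a word is normal whenever all its subwords of length two are normal. Equivalently, the relations have a quadratic Gröbner basis. The notion of a $\mathrm{PBW_B}$ algebra in [IS] also allows non-lexicographic orders, which we do not consider.

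**Definition 1.1.** Non-empty words $u_1,\dots,u_n$ give an *ordered basis* of $A$ if the words $u_1^{a_1}\cdots u_n^{a_n}$, with $a_i\ge 0$, are pairwise distinct and are precisely the normal words.

**Definition 1.2.** Let $u_1,\dots,u_n\in A$ be homogeneous of positive degrees $d_1,\dots,d_n$. Put $I_0=0$ and $I_j=u_1A+\dots+u_jA$. These elements form a *right regular sequence* if $I_n=A_+$ and
$$
u_ja\in I_{j-1}\iff a\in I_{j-1}\qquad\text{for all } a\in A \text{ and } 1\le j\le n .
$$
Left regular sequences are defined symmetrically.

The $I_j$ need not be two-sided ideals. Thus Definition 1.2 is a one-sided version of Walker's normalizing sequences [W]. When all $d_j=1$, the chain $(I_j)$ is a Gröbner flag. The connection between such flags and PBW bases is due, in the noncommutative setting, to Piontkovski [Pi].

### 1.2 Main results

**Theorem 1.3.**

**I.** *Let $A$ be a PBW algebra of finite global dimension on $n$ generators. If $A$ is right noetherian, then $A$ is a domain and $H_A=(1-t)^{-n}$. If $A$ is noetherian, then $A$ is moreover Artin–Schelter regular of dimension $n$.*

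**II.** *If $A$ is right noetherian and $u_1,\dots,u_n$ give an ordered basis of $A$, then they form a right regular sequence.*

*In Parts III–V, $A$ is any algebra with a right regular sequence of length $n$.*

**III.** *If $A$ is right noetherian, then $A$ is a domain.*

**IV.** *If $A$ is left noetherian, then $A$ is Artin–Schelter regular of dimension $n$.*

**V.** *If $A$ is Artin–Schelter regular, then $A$ has a left regular sequence with the same degrees.*

Parts III–V show that an algebra with a right regular sequence is a domain as soon as it is noetherian on either side. The relations need not be quadratic:

**Corollary 1.4.** *Let $A$ be noetherian, and suppose that for some ordered set of homogeneous generators the algebra of leading monomials has finite global dimension. Then $A$ is an Artin–Schelter regular domain.*

**Corollary 1.5.** *The noetherian non-regular algebras of [RS] have no ordered basis for any choice of homogeneous generators. In particular, they are not PBW.*

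We do not prove the converse statement that a regular PBW algebra is noetherian, which is a case of the Artin–Schelter conjecture. Nor do we settle (Q1) for algebras without a regular sequence.

The proofs descend along the cyclic modules $A/I_j$, each of which carries an injective endomorphism. Part III uses the fact that the largest submodule of smaller dimension is stable under this endomorphism. Part IV is the main step. We invert the endomorphism and use local cohomology to produce a left module. An explicit Yoneda product shows that this module is cyclic. Left noetherianity then makes its Betti numbers finite, which removes all unwanted Ext groups. The use of duals of local cohomology follows Artin–Zhang [AZ] and Van den Bergh [V], but their $\chi$ condition is not assumed here.

## 2 Auxiliary results

In this section $A$ has a right regular sequence $u_1,\dots,u_n$. No chain condition is imposed. Unless stated otherwise, modules are right modules and Ext is taken over $A$.

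### 2.1 The top Ext class

Put $M_j=A/I_j$, so that $M_0=A$ and $M_n=\mathbb K$. Left multiplication by $u_j$ induces an injective endomorphism $\theta_j$ of $M_{j-1}$ of degree $d_j$. This gives exact sequences
$$
0\to M_{j-1}\xrightarrow{\ \theta_j\ }M_{j-1}\to M_j\to0. \tag{2.1}
$$
Consequently
$$
H_{M_j}=\prod_{i>j}(1-t^{d_i})^{-1}. \tag{2.2}
$$
By iterated mapping cones, $M_j$ has a resolution of length at most $j$ by finitely generated free modules. In particular, $A$ has global dimension at most $n$. We fix such a resolution $F$ of $\mathbb K$.

Let $\delta_j\in\operatorname{Ext}^1(M_j,M_{j-1})$ be the class of (2.1). Consider the Yoneda products
$$
\gamma_j=\delta_1\cdots\delta_j\in\operatorname{Ext}^j(M_j,A),\qquad
c_j=\delta_{j+1}\cdots\delta_n\in\operatorname{Ext}^{n-j}(\mathbb K,M_j),
$$
where empty products are identity maps. Then $\gamma_n=\gamma_jc_j$ for all $j$. Write $C_j$ for the left module $\operatorname{Ext}^j(M_j,A)$.

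**Lemma 2.1.** *We have $C_j=A\gamma_j\neq0$. For $j\ge1$, multiplication by $\delta_j$ identifies $C_j$ with $C_{j-1}/C_{j-1}\theta_j$, and there is $v_j\in A_{d_j}$ with $\gamma_{j-1}\theta_j=v_j\gamma_{j-1}$. In particular, $A$ has global dimension $n$.*

*Proof.* We have $C_0=A\gamma_0$. Since $\operatorname{Ext}^j(M_{j-1},A)=0$, the sequence (2.1) gives an exact sequence of left modules
$$
C_{j-1}\xrightarrow{\ \cdot\,\theta_j\ }C_{j-1}\xrightarrow{\ \cdot\,\delta_j\ }C_j\to0 .
$$
By induction, $C_{j-1}$ is generated by the non-zero homogeneous element $\gamma_{j-1}$. This gives $v_j$ and shows that $\gamma_j$ generates $C_j$. As $\theta_j$ raises degrees, $\gamma_{j-1}$ is not in the image of the first map. Hence $\gamma_j\ne0$. ∎

**Lemma 2.2.** *Each $c_j$ is non-zero. If $j<n$, then $c_j\notin\theta_{j+1}\operatorname{Ext}^{n-j}(\mathbb K,M_j)$.*

*Proof.* The first claim follows from $\gamma_jc_j=\gamma_n\neq0$. If $c_j=\theta_{j+1}c$, then
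$$
\gamma_n=\gamma_j\theta_{j+1}c=v_{j+1}(\gamma_jc)\in A_+C_n .
$$
This is impossible for degree reasons, since $\gamma_n$ is a non-zero homogeneous generator of $C_n$. ∎

### 2.2 Local cohomology

Call a module *torsion* if each of its elements is killed by some $A_{\ge r}$. Let $\Gamma X$ be the largest torsion submodule of $X$. The derived functors of $\Gamma$ are
$$
\mathrm H^i(X)=\varinjlim_r\operatorname{Ext}^i(A/A_{\ge r},X),
$$
and their values are torsion right modules.

Each $A/A_{\ge r}$ is finite dimensional, so it has a finite resolution by finitely generated free modules. Hence the functors $\mathrm H^i$, like $\operatorname{Ext}^i(\mathbb K,-)$, commute with direct limits.

For $i>0$, the spaces $\operatorname{Tor}_i(\mathbb K,A/A_{\ge r})$ and $\operatorname{Tor}_i(A/A_{\ge r},\mathbb K)$ lie in degrees $\ge r$. Indeed, they embed in the corresponding $\operatorname{Tor}_{i-1}$ of $A_{\ge r}$. Applying this to the second space and dualizing, we get $\mathrm H^i(\mathbb K)=0$ for $i>0$.

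The next two lemmas are standard for noetherian algebras. We include proofs because we need them without a chain condition on right ideals.

**Lemma 2.3.** *If $\mathrm H^i(X)=0$ for all $i\ne m$, then $\operatorname{Ext}^i(\mathbb K,X)\cong\operatorname{Ext}^{i-m}(\mathbb K,\mathrm H^m(X))$ for all $i$.*

*Proof.* Let $Q$ be an injective module. By adjunction,
$$
\operatorname{Hom}(F,\Gamma Q)=\varinjlim_r\operatorname{Hom}(F\otimes_AA/A_{\ge r},\,Q).
$$
Therefore
$$
\operatorname{Ext}^i(\mathbb K,\Gamma Q)=\varinjlim_r\operatorname{Hom}\bigl(\operatorname{Tor}_i(\mathbb K,A/A_{\ge r}),\,Q\bigr).
$$
For $i>0$ the $r$-th Tor space is finite dimensional and lies in degrees $\ge r$. So the transition map to it from the $r'$-th space vanishes for $r'\gg r$, and the limit is zero.

Now let $Q^\bullet$ be an injective resolution of $X$. The complex $\Gamma Q^\bullet$ consists of $\operatorname{Hom}(\mathbb K,-)$-acyclic modules, and its only cohomology is $\mathrm H^m(X)$, in degree $m$. Since $\operatorname{Hom}(\mathbb K,\Gamma Q^\bullet)=\operatorname{Hom}(\mathbb K,Q^\bullet)$, the result follows. ∎

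**Lemma 2.4.** *Let $Z$ be a torsion module with $\dim\operatorname{Hom}(\mathbb K,Z)=1$. Then $D=Z^*$ is a cyclic left module, and $\operatorname{Ext}^i(\mathbb K,Z)\cong\operatorname{Tor}_i(\mathbb K,D)^*$ for all $i$.*

*Proof.* Choose a homogeneous linear functional $\lambda$ on $Z$ that is non-zero on the socle. The formula $z\mapsto(a\mapsto\lambda(za))$ defines a homogeneous homomorphism $Z\to A^*$ of right modules. Its kernel is torsion and has zero socle, so it is zero.

Thus $Z$ has finite dimensional components, $Z=D^*$, and $D$ is a quotient of a shift of the left module $A$. Finally, $\operatorname{Hom}(F,D^*)=(F\otimes_AD)^*$. ∎

## 3 Proof of Part II of Theorem 1.3

For finite or right-infinite words, write $v\prec w$ if $v=pxv'$ and $w=pyw'$ for some finite word $p$ and letters $x<y$. This relation is transitive. Two distinct words of the same degree are always comparable under $\prec$, and on such words $\prec$ is the order of Section 1.1.

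Let $L(w)\subseteq A$ be the span of the normal words $v\prec w$. Every finite word $v$ equals in $A$ a linear combination of normal words $v'$ with $v'=v$ or $v'\prec v$. Hence $L(w)$ contains the image of every finite word $v\prec w$. Since $v\prec w$ implies $vx\prec w$ for each letter $x$, the space $L(w)$ is a right ideal.

**Lemma 3.1.** *Let $A$ be right noetherian. Suppose that $u$ is a non-empty word and that $u^sw$ is normal for all $s\ge0$. Then $w\not\prec u^\infty$.*

*Proof.* Otherwise $w\prec u^s$ for some $s$. The right ideals $L(u^{ks})$, $k\ge1$, form an ascending chain. The normal word $u^{ks}w$ lies in $L(u^{(k+1)s})$ but not in $L(u^{ks})$. So the chain does not stabilize. ∎

Now let $u_1,\dots,u_n$ give an ordered basis of a right noetherian algebra $A$. Let $\mathcal N_j$ be the set of words $u_j^{a_j}\cdots u_n^{a_n}$, and put $\omega_j=u_j^\infty$. We claim that for a normal word $w$,
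$$
w\prec\omega_j\iff w\notin\mathcal N_j. \tag{3.1}
$$
The implication from left to right is Lemma 3.1. A normal word outside $\mathcal N_j$ begins with some $u_i$, $i<j$. So for the converse it suffices to show that $u_i\prec\omega_j$ whenever $i<j$. We use induction on $i$.

First, $\omega_i\ne\omega_j$, since otherwise a power of $u_i$ would equal a power of $u_j$. Every $u_j^s$ lies in $\mathcal N_i$, so
$$
u_j^s\not\prec\omega_i\quad\text{for all } s. \tag{3.2}
$$
Hence $\omega_i\prec\omega_j$. Thus either $u_i\prec\omega_j$, as required, or $u_i$ is a prefix of $\omega_j$.

In the second case, $u_j^s=u_iw$ for some $s$ and some normal word $w$. If $w\in\mathcal N_i$, then $u_j^s$ has two different expressions as an ordered product, contrary to Definition 1.1. So $w$ begins with $u_h$ for some $h<i$. By induction $u_h\prec\omega_i$, whence $u_j^s=u_iw\prec u_i\omega_i=\omega_i$. This contradicts (3.2), and (3.1) is proved.

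By (3.1), the right ideal $L(\omega_j)$ contains $u_1,\dots,u_{j-1}$ and is spanned by words beginning with one of them. Therefore $L(\omega_j)=I_{j-1}$, and $\mathcal N_j$ is a basis of $A/I_{j-1}$.

If $v\prec\omega_j$, then $u_jv\prec u_j\omega_j=\omega_j$. Hence $u_jI_{j-1}\subseteq I_{j-1}$. The induced endomorphism of $A/I_{j-1}$ maps the basis $\mathcal N_j$ injectively into itself, so it is injective. Finally, $I_n$ contains every non-empty normal word, so $I_n=A_+$. ∎

**Remark 3.2.** Noetherianity was used only to obtain (3.1). If $u_1<\dots<u_n$ are the generators themselves, then (3.1) is evident, and Part II needs no chain condition.

## 4 Proof of Part III of Theorem 1.3

Let $A$ be right noetherian with a right regular sequence. Every finitely generated right module $X$ has a finite resolution by finitely generated free modules. By (2.2),
$$
H_X=\frac{q_X(t)}{\prod_{i=1}^n(1-t^{d_i})},\qquad q_X\in\mathbb Z[t,t^{-1}].
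$$
For $X\neq0$, let $d(X)\in\{0,\dots,n\}$ be the order of the pole of $H_X$ at $t=1$, and put $d(0)=-\infty$.

Hilbert series have non-negative coefficients. So $d(X)=\max\{d(Y),d(X/Y)\}$ for every submodule $Y\subseteq X$. Also $q_X(1)$ is a non-negative integer, which is positive exactly when $d(X)=n$.

**Lemma 4.1.** *Every non-zero submodule $Y$ of $M_j$ satisfies $d(Y)=n-j$.*

*Proof.* We use descending induction on $j$, the case $M_n=\mathbb K$ being clear. Assume the statement for $M_j$, and write $M=M_{j-1}$ and $\theta=\theta_j$.

Since $M$ is noetherian, it has a largest submodule $T$ with $d(T)<n-j+1$. For a homogeneous $y\in M$, the modules $yA$ and $\theta(y)A$ are isomorphic up to a shift. Hence $y\in T$ if and only if $\theta(y)\in T$. It follows that $T\cap\theta M=\theta T$, so $T/\theta T$ embeds in $M_j$.

If $T\neq0$, then $T/\theta T$ is non-zero and has Hilbert series $(1-t^{d_j})H_T$. Therefore $d(T/\theta T)=d(T)-1<n-j$, contrary to the induction hypothesis. Thus $T=0$. ∎

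We finish with the usual rank argument; compare [Ra, W, ATV]. Let $a\in A$ be non-zero and homogeneous, and let $Y$ be its right annihilator. Since $aA$ is a shift of $A/Y$, we have
$$
q_{aA}(1)+q_Y(1)=q_A(1)=1 .
$$
By Lemma 4.1, $d(aA)=n$, so $q_{aA}(1)\ge1$. Hence $q_Y(1)=0$, that is, $d(Y)<n$. By Lemma 4.1 again, $Y=0$. So $A$ has no homogeneous zero divisors, and is therefore a domain. ∎

## 5 Proof of Parts IV and V of Theorem 1.3

**Lemma 5.1.** *Let $A$ be left noetherian with a right regular sequence. Then for $0\le j\le n$,*
$$
\mathrm H^i(M_j)=0\ \text{ for } i\ne n-j,\qquad \operatorname{Ext}^{n-j}(\mathbb K,M_j)=\mathbb K c_j .
$$

*Proof.* For $j=n$ we have $M_n=\mathbb K$, and the statement follows from Section 2.2. Assume it for some $j\ge1$, and put
$$
m=n-j,\qquad M=M_{j-1},\qquad \theta=\theta_j,\qquad E^i=\operatorname{Ext}^i(\mathbb K,M).
$$
Each $E^i$ is a subquotient of $\operatorname{Hom}(F_i,M)$, so its grading is bounded below.

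*Step 1: the $\theta$-torsion of $E^{m+1}$.* The sequence (2.1) yields exact sequences
$$
E^i\xrightarrow{\ \theta\ }E^i\to\operatorname{Ext}^i(\mathbb K,M_j)\xrightarrow{\ \delta_j\ }E^{i+1}\xrightarrow{\ \theta\ }E^{i+1}.
$$
For $i<m$, the middle term vanishes by Lemma 2.3. For $i=m$, it is spanned by $c_j$, and $\delta_jc_j=c_{j-1}\ne0$ by Lemma 2.2. So for every $i\le m$, the map $\theta$ is surjective on $E^i$. Since $\theta$ has positive degree and $E^i$ is bounded below,
$$
E^i=0\quad\text{for } i\le m. \tag{5.1}
$$
The kernel of $\theta$ on $E^{m+1}$ is $\mathbb Kc_{j-1}$. By Lemma 2.2, this line meets $\theta E^{m+1}$ trivially. Hence
$$
\bigcup_{s\ge1}\ker\bigl(\theta^s:E^{m+1}\to E^{m+1}\bigr)=\mathbb Kc_{j-1}. \tag{5.2}
$$

*Step 2: a cyclic left module.* Let $M[\theta^{-1}]$ be the graded direct limit of $M\xrightarrow{\theta}M\xrightarrow{\theta}\cdots$, and put $N=M[\theta^{-1}]/M$.

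The module $N$ is the union of the modules $\theta^{-s}M/M$. Each of these has a finite filtration whose factors are shifts of $M_j$. By the induction hypothesis, $\mathrm H^i(N)=0$ for $i\ne m$. Put $Z=\mathrm H^m(N)$.

Since $\operatorname{Ext}^i(\mathbb K,-)$ commutes with direct limits, we have exact sequences
$$
E^i\to E^i[\theta^{-1}]\to\operatorname{Ext}^i(\mathbb K,N)\to E^{i+1}\to E^{i+1}[\theta^{-1}]. \tag{5.3}
$$
Take $i=m$. By (5.1) and (5.2), the space $\operatorname{Ext}^m(\mathbb K,N)$ is one-dimensional. By Lemma 2.3, so is $\operatorname{Hom}(\mathbb K,Z)$. Lemma 2.4 now shows that $D=Z^*$ is a cyclic left module, and that
$$
\operatorname{Ext}^i(\mathbb K,N)\cong\operatorname{Tor}_{i-m}(\mathbb K,D)^*\quad\text{for all } i.
$$

*Step 3: the chain condition.* As $A$ is left noetherian, $D$ has a resolution by finitely generated free modules. So every $\operatorname{Ext}^i(\mathbb K,N)$ is finite dimensional. By (5.3), the map $E^i\to E^i[\theta^{-1}]$ has finite dimensional cokernel.

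The image of this map is bounded below. On the other hand, if $E^i[\theta^{-1}]\neq0$, then it has non-zero components in arbitrarily negative degrees. Therefore
$$
\operatorname{Ext}^i(\mathbb K,M[\theta^{-1}])=E^i[\theta^{-1}]=0\quad\text{for all } i.
$$
Together with (5.2), this gives $E^{m+1}=\mathbb Kc_{j-1}$.

By induction on length, $\operatorname{Ext}^i(T,M[\theta^{-1}])=0$ for all finite dimensional $T$ and all $i$. So $M[\theta^{-1}]$ has no local cohomology. Hence $\mathrm H^i(M)\cong\mathrm H^{i-1}(N)$, which vanishes for $i\ne m+1$. This is the statement for $j-1$. ∎

*Proof of Part IV.* Take $j=0$ in Lemma 5.1. With Lemma 2.3, it shows that $\operatorname{Ext}^i(\mathbb K,A)$ vanishes for $i<n$ and is one-dimensional for $i=n$. By Lemma 2.1, the global dimension is $n$, so these groups also vanish for $i>n$.

Thus $\operatorname{Hom}(F,A)$ is a free resolution of a shift of the left module $\mathbb K$. Dualizing it again gives the same condition on the left. Polynomial growth follows from (2.2). ∎

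*Proof of Part V.* Let $A$ be regular. Its dimension is $n$ by Lemma 2.1. We claim that $\operatorname{Ext}^i(M_j,A)=0$ for $i<j$. This holds for $j=n$ by regularity. Suppose it holds for $j$, and let $i<j-1$. By (2.1), $\theta_j$ acts surjectively on $\operatorname{Ext}^i(M_{j-1},A)$. This space is bounded below, so it is zero, and the claim follows by descending induction.

In particular $\operatorname{Ext}^{j-1}(M_j,A)=0$, so
$$
\theta_j\ \text{ acts injectively on }\ C_{j-1}. \tag{5.4}
$$
Let $J_j$ be the annihilator of $\gamma_j$. Then $J_0=0$ and $J_n=A_+$, and Lemma 2.1 gives $J_j=J_{j-1}+Av_j$. Since $av_j\gamma_{j-1}=a\gamma_{j-1}\theta_j$, condition (5.4) says that $av_j\in J_{j-1}$ if and only if $a\in J_{j-1}$. So $v_1,\dots,v_n$ is a left regular sequence. ∎

## 6 Proof of Part I of Theorem 1.3 and of the corollaries

Let $A$ be a right noetherian PBW algebra of finite global dimension, with generators $x_1<\dots<x_n$. By Priddy's theorem [PP, Chapter 4], $A$ is Koszul, and $\dim\operatorname{Tor}_i(\mathbb K,\mathbb K)$ is the number of words of length $i$ in which no two adjacent letters form a normal word.

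Consider the directed graph with an arrow $x\to y$ whenever $xy$ is not normal. Finiteness of the global dimension means that this graph has no oriented cycles, loops included. In particular, all $x_j^2$ are normal.

Let $i<j$. If $x_jx_i$ were normal, then every $x_j^sx_i$ would be normal, contrary to Lemma 3.1. So $x_jx_i$ is not normal. As there are no cycles of length two, $x_ix_j$ is normal.

Thus $x_1,\dots,x_n$ give an ordered basis, and $H_A=(1-t)^{-n}$. Part I now follows from Parts II, III and IV. ∎

*Proof of Corollary 1.4.* A noetherian graded algebra has subexponential growth [SZ1]. So the algebra of leading monomials, which has the same Hilbert series as $A$, contains no free subalgebra on two monomials.

Anick [An, Theorem 6 and its proof] showed that if such a monomial algebra has finite global dimension, then there are finitely many words $u_1,\dots,u_n$, his *atoms*, such that every non-zero monomial is uniquely of the form $u_1^{a_1}\cdots u_n^{a_n}$ and all these products are non-zero; see also [G, Section 2]. In our terms, $A$ has an ordered basis. Parts II, III and IV apply. ∎

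*Proof of Corollary 1.5.* By Parts II and IV, a noetherian algebra with an ordered basis is regular. The last assertion follows from Part I. ∎

## 7 More remarks

### 7.1 PBW domains need not be regular

Corollary 1.5 shows that the PBW hypothesis matters. The following example shows that the chain condition matters as well, so the three-variable equivalence of [IS] between domains and regular algebras fails in four variables. Up to notation, it is the degenerate member of the family in [RS].

Let $G$ be the Heisenberg group with generators $u,v,t$, where $v$ is central and $tu=uvt$. Its group algebra is a domain, since $G$ is orderable. Let $A$ be the subalgebra generated by
$$
x_1=ut,\qquad x_2=t,\qquad x_3=vt,\qquad x_4=uvt,
$$
graded by the exponent of $t$. Then
$$
x_2x_1=x_4x_2=x_1x_3,\qquad x_3x_1=x_4x_3=x_2x_4,\qquad x_3x_2=x_2x_3,\qquad x_4x_1=x_1x_4 .
$$
These relations replace each $x_jx_i$ with $j>i$ by a smaller word. Moreover,
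$$
x_1^ax_2^bx_3^cx_4^e=u^{a+e}\,v^{\binom{a+e}{2}+c+e(b+c+1)}\,t^{a+b+c+e}.
$$
The right-hand side determines $a+e$ and $b+c$, and then $c$ and $e$ by division with remainder. So the ordered monomials are linearly independent, and $A$ is a PBW domain. By Remark 3.2, $x_1,\dots,x_4$ is a right regular sequence, so $A$ has global dimension 4.

Here $C_1=A/Ax_1$. Since $x_2x_1=x_1x_3$, the map $\theta_2$ acts on $C_1$ as right multiplication by $x_3$. It kills the non-zero class of $x_4$, because $x_4x_3=x_3x_1$. So (5.4) fails, and $A$ is not regular.

### 7.2 Twisted potentials

Iyudu and Shkarin conjectured that a quasipotential algebra with Hilbert series $(1-nt+nt^k-t^{k+1})^{-1}$ is a domain precisely when it is twisted potential. The "only if" half fails for $(n,k)=(7,2)$.

Take the graph formed by a triangle and a disjoint 4-cycle. Let $A$ have its vertices as generators, with adjacent generators commuting. This is the enveloping algebra of a Lie algebra, hence a domain. By the Cartier–Foata formula, its Hilbert series is $(1-7t+7t^2-t^3)^{-1}$. Its quasipotential is the alternating tensor in the three vertices of the triangle. This tensor has rank $3<7$ as an element of $A_1\otimes A_1^{\otimes 2}$, so $A$ is not twisted potential.

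### 7.3 The converse

Step 3 of Lemma 5.1 uses left noetherianity only for $n$ specific cyclic modules. The argument therefore gives no control over arbitrary one-sided ideals of a regular PBW algebra. We do not know whether every such algebra is noetherian. Even in four variables, the computer classification of Ingalls [In] does not establish the domain property for all members of its PBW families. By Theorem 1.3, a positive answer would show that a PBW algebra of finite global dimension is regular if and only if it is noetherian.
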